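\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Cp}{\mathbb C_+}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\jp}[1]{\langle#1\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Hierarchical localization for arbitrary distributions]{Localization in the Hierarchical Anderson Model with an Arbitrary Single-Site Distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the hierarchical Anderson model with geometrically decaying hopping has only pure point spectrum for every i.i.d.\ potential, Bernoulli included, in every finite spectral dimension. For potentials with bounded conditional densities, the same holds for every summable hopping.
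\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the spectral type of the hierarchical Anderson model. Our starting point is the localization theorem of Kritchevski \cite{K1}, which assumes fast decay of the hopping and an absolutely continuous potential. We show that either assumption can be dropped. We begin with the model, in the notation of \cite{K1}; see \cite{Bo,M,vSW2} for background.

Let $X$ be a countably infinite set with a sequence of partitions, whose members are called \emph{clusters} of rank $r=0,1,\dots$. Clusters of rank $0$ are single points. A cluster of rank $r\ge1$ is the union of $n_r$ clusters of rank $r-1$, which are its \emph{children} and each other's \emph{siblings}. Any two points lie in a common cluster. We take $n_r\ge2$, since ranks with $n_r=1$ can be merged. Write $N_r=n_1\cdots n_r$, and let $Q_r(x)$ be the cluster of rank $r$ containing $x$. Given $p_r>0$ with $\sum_{r\geq1} p_r\le1$, the hierarchical Laplacian on $l^2(X)$ is
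\[
\Delta=\sum_{r\ge1}p_rE_r,\qquad (E_r\psi)(x)=\frac1{N_r}\sum_{y\in Q_r(x)}\psi(y).
\]
It has pure point spectrum. If $n_r=n$ and $p_r\asymp\rho^{-r}$ with $\rho>1$, its spectral dimension is ${\rm d}=2\log n/\log\rho$ \cite{K1}.

Let $\PP$ be a probability measure on $\R^X$, let $V_\omega$ be multiplication by $\omega\in\R^X$, and set $H_\omega=\Delta+V_\omega$. We call $\PP$ \emph{conditionally a.c.} if each $\omega(x)$ has a density when the other coordinates are given. If one constant bounds all these densities, we say that $\PP$ has \emph{bounded conditional densities}. We prove the following.

\begin{thm}\label{main}
The operator $H_\omega$ has only pure point spectrum for $\PP$-a.e.\ $\omega$ in each of the following cases.

\noindent{\rm(1)} The $\omega(x)$ are i.i.d.\ with an arbitrary distribution, $\sup_r n_r<\infty$, and there are $0<c_1\le c_2<1$ with $c_1^r\le p_r\le c_2^r$ for large $r$.

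\noindent{\rm(2)} $\PP$ has bounded conditional densities.

\noindent{\rm(3)} $\PP$ is conditionally a.c.\ and $\sum_r p_r\log(1/p_r)<\infty$.
\end{thm}

\noindent{\bf Remark 1.} Part (1) covers every ${\rm d}\in(0,\infty)$, all energies and all disorder strengths. No regularity or moment condition is imposed, so Bernoulli potentials are allowed. Parts (2) and (3) place no restriction on $(n_r)$, and (2) places none on $(p_r)$.

\noindent{\bf Remark 2.} Molchanov \cite{M} proved localization for Cauchy potentials. The theorem of \cite{K1} treats conditionally a.c.\ measures under a hypothesis that forces $p_rN_{r-1}\to0$. It is contained in (3), and it was extended to ${\rm d}<4$ in \cite{K2}. The closest result to ours is due to von Soosten and Warzel \cite{vSW1}. They obtained pure point spectrum in all finite spectral dimensions for $n_r=2$, exponentially decaying $p_r$, and i.i.d.\ potentials with a bounded density. They also showed that there is never any absolutely continuous spectrum \cite{vSW2}. The theorem of Jiang and Shi \cite{JS} on power-law hopping applies here at large disorder, to distributions that are H\"older continuous with exponent above ${\rm d}/({\rm d}+2)$. We know of no earlier result for distributions with atoms. The hierarchical Anderson--Bernoulli model of \cite{LSZ} is a different operator, with the usual lattice Laplacian and a hierarchical background potential.

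\noindent{\bf Remark 3.} The main step for (1) is Theorem \ref{key}. It says that the renormalization map studied in \cite{vSW1} smooths every nondegenerate distribution, down to scales far below the level spacing. Its proof adapts the partition proof of incidence bounds for Cartesian products \cite{ST}, used in the spirit of Elekes \cite{El}, and a counting of exceptional parameters like that of Kaufman \cite{Ka}. It also uses decompositions into two-point measures, as in \cite{AGKW}. Expansion arguments have been applied to singular distributions for other operators in \cite{Bou,LPPS}.

\noindent{\bf Remark 4.} We do not decide whether the logarithm in (3) can be removed for unbounded densities. Nor do we treat singular distributions when $p_r$ violates the bounds in (1), or prove dynamical localization.

\section{The cluster resolvents}

In this section $\omega$ is fixed and $H=H_\omega$. We derive two recursions, and from them a deterministic condition that excludes continuous spectrum. Lebesgue measure is written $|\cdot|$. We use the chordal metric $\chi(z,w)=|z-w|/(\jp z\jp w)$ on the Riemann sphere, where $\jp z=(1+|z|^2)^{1/2}$. Put $\hat\R=\R\cup\{\infty\}$.

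For a cluster $Q$ of rank $r$, let $H_Q$ be the restriction of $V_\omega+\sum_{s\le r}p_sE_s$ to $l^2(Q)$. Set
\[
\varphi_Q=N_r^{-1/2}\mathbf 1_Q,\qquad F_Q(z)=\langle\varphi_Q,(H_Q-z)^{-1}\varphi_Q\rangle .
\]
If $Q'$ runs over the children of $Q$, then $H_Q=\bigoplus H_{Q'}+p_r|\varphi_Q\rangle\langle\varphi_Q|$. The rank-one formula gives
\begin{gather}
F_Q=T_r\Big(\sum F_{Q'}\Big),\qquad T_r(s):=\frac{s}{n_r+p_rs},\label{rec}\\
(H_Q-z)^{-1}\mathbf 1_Q=(1-p_rF_Q(z))\bigoplus(H_{Q'}-z)^{-1}\mathbf 1_{Q'}.\label{vec}
\end{gather}

Fix $x\in X$ and abbreviate $Q_r=Q_r(x)$, $F_r=F_{Q_r}$, $\varphi_r=\varphi_{Q_r}$. Let $\mu$ be the spectral measure of $H$ and $\delta_x$, and let $G(z)=\int(\la-z)^{-1}d\mu(\la)$. For $r\ge1$ put $k_r=n_r^{-1}\sum F_{Q'}$, summed over the siblings $Q'$ of $Q_{r-1}$. This function depends only on $\omega$ in $Q_r\setminus Q_{r-1}$, and
\begin{equation}\label{poles}
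k_r(z)=\sum_{i}\frac{w_i}{\la_i-z},\qquad w_i\ge0,\quad\sum_i w_i\le1,
\end{equation}
where the $\la_i$ are the eigenvalues of $\bigoplus H_{Q'}$. There are fewer than $N_r$ of them. For $L,t>0$,
\begin{equation}\label{weak}
|\{e\in\R:|k_r(e)|>L\}|\le\frac2L,\qquad \int_\R\min\Big(1,\frac{t^2k_r'(e)}{N_r}\Big)de\le4t .
\end{equation}
The first bound is Boole's equality. The second is a form of a lemma in \cite{M}: by subadditivity of $\min(1,\cdot)$, the integral is at most $\sum_i4t(w_i/N_r)^{1/2}$.

The set $Q_r$ is coupled to its complement only through $\varphi_r$. By the Schur complement formula, the compression of $(H-z)^{-1}$ to $l^2(Q_r)$ is therefore
\begin{equation}\label{schur}
\big(H_{Q_r}+S_r(z)|\varphi_r\rangle\langle\varphi_r|-z\big)^{-1},\qquad z\in\Cp .
\end{equation}
Here $S_r$ is analytic, $\im S_r<0$, and $S_r$ depends only on $\omega$ outside $Q_r$. Compressing \eqref{schur} further to $Q_{r-1}$ gives
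\begin{equation}\label{self}
S_{r-1}=\frac1{n_r}\,\frac{b_r}{1+b_rk_r},\quad b_r:=p_r+S_r,\qquad G(z)=\frac1{\omega(x)+S_0(z)-z}.
\end{equation}

Define the summable sequences
\[
\bar p_r=\sum_{s\ge r}\frac{N_r}{N_s}\,p_s\ \le\ \hat p_r=\sum_{s\ge r}(3/4)^{s-r}p_s .
\]
Call $e\in\R$ \emph{tame} if it is not a pole of any $k_r$ and
\begin{equation}\label{tame}
\sum_r(\hat p_rk_r(e))^2<\infty,\qquad
\sum_r\frac{\hat p_r^2k_r'(e)}{N_r}\exp\Big(-2\sum_{s<r}\bar p_sk_s(e)\Big)<\infty .
\end{equation}
In particular, a point $e$ that is not a pole is tame if
\begin{equation}\label{easy}
\sum_r\big(\hat p_r|k_r(e)|+\hat p_r^2k_r'(e)/N_r\big)<\infty .
\end{equation}

\begin{prop}\label{det}
If $e$ is tame, then either $\mu(\{e\})>0$ or $\int(\la-e)^{-2}d\mu(\la)<\infty$. The continuous part $\mu_{\rm cont}$ gives no weight to the tame energies.
\end{prop}

\begin{proof}
The compression of $H$ to $l^2(Q_R)$ is $H_{Q_R}+(\bar p_R-p_R)|\varphi_R\rangle\langle\varphi_R|$. Its Green function $G^R$ is given by \eqref{self} with the terminal value $b_R=\bar p_R$. By strong resolvent convergence, $G^R\to G$ on $\Cp$. In this proof $S_r$ and $b_r$ refer to the compression, and all constants are independent of $R$.

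Put $\theta_r=\hat p_r|k_r(e)|$ and choose $r_0\geq1$ with $\theta_r\le1/3$ for $r>r_0$. Backward induction in \eqref{self} gives $|b_r(e)|\le\hat p_r$ for $r_0\le r\le R$. Since $\bar p_{r-1}=p_{r-1}+\bar p_r/n_r$, the numbers $\eps_r=|b_r(e)-\bar p_r|/\hat p_r$ satisfy $\eps_R=0$ and $\eps_{r-1}\le\frac23\eps_r+\theta_r$. Hence $\sum\eps_r^2\le9\sum\theta_r^2$, and at $e$ we have
\[
\sum_{r_0<r\le R}|\log(1+b_rk_r)-\bar p_rk_r|\le\sum(\theta_r^2+\eps_r\theta_r)\le C .
\]
Differentiating \eqref{self} and using \eqref{tame}, we obtain
\[
-S_{r_0}'(e)=\sum_{r=r_0+1}^R\frac{N_{r_0}}{N_r}\,b_r^2k_r'\prod_{s=r_0+1}^r(1+b_sk_s)^{-2}\le C .
\]
Up to a real constant, $-S_{r_0}$ is the Borel transform of a positive measure. Therefore $|S_{r_0}(e+i\eta)-S_{r_0}(e)|\le C\eta$.

By \eqref{self}, $G^R$ is a M\"obius function of $S_{r_0}$. Its matrix does not depend on $R$, is analytic and invertible near $e$, and is real at $e$. So $\chi(G^R(e+i\eta),G^R(e))\le C\eta$ for small $\eta$. Along a subsequence $G^R(e)$ tends to some $c\in\hat\R$, and then $\chi(G(e+i\eta),c)\le C\eta$.

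If $c=\infty$, then $\mu(\{e\})=\lim_{\eta\downarrow0}\eta|G(e+i\eta)|>0$. Otherwise $\im G(e+i\eta)=O(\eta)$, which is the second alternative. The last claim follows because the set where $\im G(e+i0)=0$ is $\mu$-null.
\end{proof}

\section{The concentration estimate}

In this section we assume the hypotheses of Theorem \ref{main}(1), and that the law of $\omega(x)$ is not a point mass. Logarithms are to base $2$. Constants $C$ depend only on $\bar n=\sup n_r$ and on $(p_r)$. Note that $p_r\ge2^{-Cr}$.

For $e\in\R$, let $\xi_r=\xi_r(e)\in\hat\R$ have the law of $F_Q(e)$, where $Q$ has rank $r$. By \eqref{rec}, $\xi_r$ is $T_r$ applied to a sum of $n_r$ independent copies of $\xi_{r-1}$. The sum is $\infty$ whenever one of its terms is, because all residues have the same sign. We picture this recursion as a tree and identify nodes with their values.

Let $\cE$ be the set of $e$ such that $\PP(\xi_r(e)=\infty)>0$ for some $r$. It is countable, since the expected counting measure of the poles of $F_Q$ is finite. For a measure $\nu$ on $\hat\R$, put
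\[
q(\nu,\delta)=\sup\{\nu(A):\operatorname{diam}_\chi A\le\delta\}.
\]
Write $q_r(\delta)$ for this quantity when $\nu$ is the law of $\xi_r$.

\begin{thm}\label{key}
Every $e_0\notin\cE$ has a neighborhood $U$ such that, for all large $\ell$ and all $e\in U$,
\[
q_r(2^{-\ell})\le2^{-\ell+\sqrt\ell}\qquad\text{for }\ \ell^{0.1}\le r\le\ell^{0.4}.
\]
\end{thm}

We first prove a weak form of this bound (Proposition \ref{rough}). We then use it to split the law of $\xi_r$ into two-point measures at any prescribed scale (Proposition \ref{pairs}). Fourier analysis of many such two-point variables finishes the proof. Three elementary facts are used throughout.

(A) $q(\nu,K\delta)\le CKq(\nu,\delta)$ for $K\ge1$.

(B) $\PP(|\xi_r|\ge1/\delta)\le q_r(2\delta)$. A sum of independent terms, one of which is a copy of $\xi_r$, falls in a given interval of length $\delta$ with probability at most $q_r(\delta)$.

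(C) The maps $T_r$ are uniformly bi-Lipschitz for $\chi$. With $\Theta_r(s)=n_r+p_rs=n_r/(1-p_rT_r(s))$, we have
\begin{equation}\label{diff}
T_r(s)-T_r(s')=\frac{n_r(s-s')}{\Theta_r(s)\Theta_r(s')}.
\end{equation}
If $R\ge1$, $|s|\le CR$ and $|T_r(s)|\le R$, then $1/R\le|\Theta_r(s)|\le CR$. So $T_r'$ lies between $1/(CR^2)$ and $CR^2$ within distance $1/(2R)$ of $s$.

\smallskip
Suppose that the law of $\xi_{r-1}$ dominates a measure $\nu$. Mark each copy of $\xi_{r-1}$ independently as \emph{good} or \emph{bad}, so that $\nu$ is its law on the event that it is good. For $K\ge1$, call the parent \emph{$K$-led} if it has a good child $x$ such that all its children have modulus at most $K\jp x$.

\begin{lem}\label{inherit}
The law $\nu'$ of the parent on the event that it is $K$-led satisfies $q(\nu',\delta/(CK^2))\le\bar n\,q(\nu,\delta)$. In particular,
\begin{equation}\label{step}
q_r(\delta)\le Cq_{r-1}(\delta).
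\end{equation}
\end{lem}

\begin{proof}
Fix the index of the leading child $x$ and the values of the other children. If one of them is $\infty$, then $x=\infty$, a single point. Otherwise their sum $y$ satisfies $\jp{x+y}\le CK\jp x$. Two leading values $x,x'$ thus obey $\chi(x+y,x'+y)\ge\chi(x,x')/(CK^2)$, and (C) gives the first claim. If all children are good, the parent is $1$-led by a child of largest modulus. With (A), this gives \eqref{step}.
\end{proof}

The next lemma removes an exceptional part of small mass. Put $\beta=1/(4\bar n^4)$.

\begin{lem}\label{repair}
If the law of $\xi_r$ dominates a measure $\nu$ of mass at least $1-\beta$, then for $m\ge1$ and $\delta>0$,
\[
q_{r+2m}\big(2^{-Cm(r+m)}\delta\big)\le C^mq(\nu,\delta)+2^{-2^m}.
\]
\end{lem}

\begin{proof}
Let $\beta'$ be the probability of a bad mark at rank $r$, and let $K=4\bar n/p_{r+1}$. At ranks $r+1$ and $r+2$, call a node good if it is $K$-led. A node of rank $r+1$ with no bad child is good. Call such a node \emph{mild} if it is not good and has exactly one bad child.

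The bad child $x$ of a mild node satisfies $|x|>K\jp{x'}$ for every other child $x'$. The sum of the children then has modulus at least $3\bar n/p_{r+1}$, so the node has modulus at most $3/(2p_{r+1})\le K$. A node is mild with probability at most $\bar n\beta'$. It is neither good nor mild with probability at most $(\bar n\beta')^2$.

A node of rank $r+2$ is good if all its children are good, except possibly for one mild child. Hence it fails to be good with probability at most $2\bar n^4\beta'^2$. By Lemma \ref{inherit}, its good part $\nu''$ satisfies $q(\nu'',2^{-C(r+1)}\delta)\le\bar n^2q(\nu,\delta)$. Now iterate $m$ times.
\end{proof}

The nonlinearity of $T_r$ enters through an incidence bound.

\begin{lem}\label{incidence}
There is $\gamma_0>0$ with the following property. Suppose that $q_r(\delta)\le\alpha$ and $q_r(\eps)\le\gamma$, where $\alpha\le\gamma\le\gamma_0$ and $\eps\le p_{r+1}/C$. Then the law of $\xi_{r+2}$ dominates a measure $\nu$ of mass at least $1-\beta$ with $q(\nu,\delta\eps^9)\le C\alpha\sqrt\gamma$.
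\end{lem}

\begin{proof}
Drop the index $r+1$ from $T,\Theta,n,p$. Write $\xi_{r+2}=T_{r+2}(Z)$ with $Z=T(x+y)+z$. Here $x$ is a grandchild, $y$ is the sum of its siblings, and $z$ is the sum of the other children. These three variables are independent. Let $B$ be the event that $|x|,|y|,|z|\le\bar n/\eps$ and $|T(x+y)|\le1/\eps$. By (B) and \eqref{step}, $\PP(B^c)\le C\gamma$. On $B$ we have $\eps\le|\Theta(x+y)|\le C/\eps$.

Divide $\R$ into cells of length $\eta=\delta\eps^7$. Call a cell \emph{heavy} if $\PP(B,\ Z\in\text{cell})>A\alpha\sqrt\gamma$, where $A$ is a large constant. The number of heavy cells is $h\le1/(A\alpha\sqrt\gamma)$. Let $B'$ be the event that $B$ occurs and $Z$ lies in a heavy cell. On $B$ we have $|Z|\le C/\eps$, so confining $\xi_{r+2}$ to a set of $\chi$-diameter $\delta\eps^9$ confines $Z$ to $C$ cells. The law of $\xi_{r+2}$ on $B\setminus B'$ therefore has the required properties, provided that $\PP(B')\le\beta/2$.

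Let $s=\lceil\theta/\gamma\rceil$, where $\theta$ is a small constant. Split the heavy cells, from left to right, into $s$ groups of at most $\lceil h/s\rceil$ cells. Realize $y$ as a nondecreasing function of a uniform variable $u\in(0,1)$, and split $(0,1)$ into $s$ equal intervals. On $B'$, define the \emph{label} to consist of the sign of $\Theta(x+y)$, the interval containing $u$, and the group containing $Z$. For fixed $x$, $z$ and sign, $Z$ is nondecreasing in $u$. So at most $4s$ labels occur for each $(x,z)$.

Let $u'$ be an independent copy of $u$. With the same $x$ and $z$, it gives $y'$ and $Z'$. By Cauchy--Schwarz,
\[
\PP(B')^2\le4s\,\PP(B'\text{ holds for both $u$ and $u'$, with equal labels}).
\]
The case $|y-y'|\le\eps$ has probability at most $2\gamma$. For the other case, fix $u,u'$ in the same interval, an event of probability $1/s$. Fix also the cells of $Z$ and $Z'$, for which there are at most $h^2/s+h$ choices. By \eqref{diff}, the quantity
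\[
Z-Z'=\frac{n(y-y')}{\Theta(x+y)\Theta(x+y')}
\]
is then confined to an interval of length $2\eta$. The two factors $\Theta$ have the same sign and have moduli in $[\eps,C/\eps]$. This restricts $x$ to two intervals, on each of which $|\partial_x(Z-Z')|\ge p\eps^6/C$. Hence $x$ lies in two intervals of length $\delta$. Given $x$, the variable $z$ lies in an interval of length $\eta\le\delta$. By (B) and \eqref{step}, this has probability at most $C\alpha^2$. Altogether
\[
\PP(B')^2\le C\Big(s\gamma+\frac{h^2\alpha^2}s+h\alpha^2\Big)\le C\Big(\theta+\gamma_0+\frac1{A^2\theta}+\frac1A\Big).
\]
Choose $\theta$ and $\gamma_0$ small, and then $A$ large.
\end{proof}

\begin{lem}\label{start}
If $e_0\notin\cE$ and $\gamma>0$, there are $r_0$, $\delta>0$ and a neighborhood $U$ of $e_0$ such that $q_{r_0}(\delta)\le\gamma$ for all $e\in U$.
\end{lem}

\begin{proof}
Let $\pi_r$ be the law of $\xi_r(e_0)$, which is carried by $\R$, and let $a_r$ be the mass of its largest atom. Since $T_{r+1}$ is injective, Cauchy--Schwarz gives $a_{r+1}\le\sum_t\pi_r(\{t\})^2\le a_r$. So $a_r\downarrow a<1$, and $\pi_r(\{\xi_r\})\to a$ in probability.

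Suppose that $a>0$. Put $a'=(a+a^2)/2$ and $A_r=\{t:\pi_r(\{t\})>a'\}$. Then $\pi_r(A_r)\to1$. A sum of $n_{r+1}$ copies of $\xi_r$ equals $n_{r+1}\max A_r$ with probability between $(a')^{\bar n}$ and $a^2+o(1)$. For large $r$, this gives an atom of $\pi_{r+1}$ outside $A_{r+1}$ with mass at least $(a')^{\bar n}$, a contradiction.

Hence $a_{r_0}<\gamma/2$ for some $r_0$. By compactness, $q(\pi_{r_0},3\delta)\le\gamma/2$ for small $\delta$. Finally, $F_Q(e)\to F_Q(e_0)$ in $\hat\R$ as $e\to e_0$, for every $\omega$. This gives the claim near $e_0$.
\end{proof}

\begin{prop}\label{rough}
Every $e_0\notin\cE$ has a neighborhood $U$ such that, for all large $b$ and all $e\in U$,
\[
q_r(2^{-b})\le2^{-b^{0.99}}\qquad\text{for }\ (\log b)^3\le r\le b^{0.99}.
\]
\end{prop}

\begin{proof}
Fix an integer $k$ with $k/3\ge(11k)^{0.995}$. Let $\la\ge\la_0$, where $\la_0$ is large in terms of $k$, and put $m=\lceil\log(2k\la)\rceil$. We claim that if $b\ge Cm(r+km)$, then
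\begin{equation}\label{epoch}
q_r(2^{-b})\le2^{-\la}\quad\Longrightarrow\quad q_{r+k(2m+2)}(2^{-11kb})\le2^{-k\la/3}.
\end{equation}
By \eqref{step}, the bound $\gamma=2^{-0.9\la}$ holds at the scale $\eps=2^{-b}$ for all the ranks involved. Put $\alpha_j=2^{-(0.9+j/3)\la}$, and suppose that $q_{r+j(2m+2)}(\eps^{1+10j})\le\alpha_j$ for some $j<k$. This holds for $j=0$. Lemmas \ref{incidence} and \ref{repair} give
\[
q_{r+(j+1)(2m+2)}(\eps^{11+10j})\le C^{m+1}2^{-0.45\la}\alpha_j+2^{-2k\la}\le\alpha_{j+1}.
\]
This proves \eqref{epoch}.

Lemma \ref{start} provides $r_0$, $b_0$ and $U$ with $q_{r_0}(2^{-b_0})\le2^{-\la_0}$ on $U$, and we are free to increase $b_0$. Iterating \eqref{epoch} gives $q_{r_i}(2^{-b_i})\le2^{-\la_i}$, where
\[
b_i=(11k)^ib_0,\qquad \la_i=(k/3)^i\la_0,\qquad r_i=O(i^2).
\]
The side condition of \eqref{epoch} asks that $b_i$ exceed a fixed polynomial in $i$, so it holds for all $i$ once $b_0$ is large. If $b_i\le b<b_{i+1}$, then $r_i=O(\log^2b)$ and $\la_i\ge cb^{0.995}$ for some $c>0$. Now apply \eqref{step}.
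\end{proof}

For the rest of the section, $e\in U$ and $\ell$ is large, uniformly in $e$. Set
\[
r_1=\lceil\log^4\ell\rceil,\quad r_2=\lceil\ell^{0.02}\rceil,\quad D=\ell^{0.03},\quad W=2\ell^{0.05},\quad\eps=2^{-D^{0.9}}.
\]
Proposition \ref{rough} applies whenever $r_1\le r\le2r_2$ and $D/4\le b\le2\ell$. For these ranks, $\PP(|\xi_r|>2^{D/3})=o(\eps)$ and $p_r=2^{-o(D)}$.

We say that $\xi_r$ has \emph{type} $(N,u,v;w)$ if it can be sampled in two steps as follows. First choose a random finite set, the \emph{cloud}, and then a uniform point of it. With probability at least $w$, the cloud must be \emph{proper}: it consists of $N$ real points, has diameter at most $2^{-u}$, and has mutual distances at least $2^{-v}$. A cloud that is not proper may always be replaced by the sampled point.

\begin{lem}\label{cloud}
Let $r_1\le r\le r_2$ and $u\ge2D$, and let $\xi_r$ have type $(N,u,v;w)$.

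\noindent{\rm(a)} $\xi_{r+1}$ has type $(N,u-D,v+D;\,1-(1-w)^2-\eps)$.

\noindent{\rm(b)} If $D\le b\le2\ell$, then $\xi_{r+2}$ has type $(N^2,u-2D,v+b+3D;\,w')$, where
\[
1-w'=2(1-w)+2\eps+2N^42^{-b^{0.99}}.
\]
\end{lem}

\begin{proof}
Put $R=2^{D/3}$. Outside an event of probability $\eps$, all the nodes involved have modulus at most $R$. Proper clouds are much smaller than $1/R$, so the bounds in (C) then hold on their convex hulls.

For (a), let $A$ be the cloud of the first child whose cloud is proper, and let $y$ be the sum of the other children. Take $T_{r+1}(A+y)$ as the new cloud.

For (b), write $\xi_{r+2}=T_{r+2}(T_{r+1}(x+y)+z+z_0)$. Here $x$ is a grandchild with cloud $A$, and $y$ is the sum of its siblings. The node $z$ is a second child, with the cloud $A'$ given by (a), and $z_0$ is the sum of the remaining children. Given $y$ and $z_0$, the new cloud is the image of $A\times A'$. The bound on its diameter follows from (C).

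It remains to separate the numbers $T_{r+1}(x+y)+z$. Two of them with the same $x$ differ by at least $2^{-v-D}$. If $x\ne x'$, the difference is
\[
f(y)=\frac{n_{r+1}(x-x')}{\Theta_{r+1}(x+y)\Theta_{r+1}(x'+y)}+z-z'.
\]
The two factors $\Theta_{r+1}$ have the same sign and have moduli in $[1/(2R),CR]$. This restricts $y$ to two intervals, on which $|f'|\ge2^{-v}p_{r+1}/(CR^5)\ge2^{-v-2D}$. So $|f(y)|>2^{-v-2D-b-1}$ unless $y$ lies in two intervals of length $2^{-b}$. Since $y$ is independent of $A$ and $A'$, this exception has probability at most $2\cdot2^{-b^{0.99}}$. Take a union bound over the at most $N^4$ quadruples $(x,x',z,z')$, and apply (C) to $T_{r+2}$.
\end{proof}

\begin{prop}\label{pairs}
For each $j\in[\ell^{0.07},2\ell]$, the variable $\xi_{r_2}$ has type $(2,j-W,j+W;\,1-2\eps)$.
\end{prop}

\begin{proof}
Call $(r,a)$ \emph{admissible} if $\xi_r$ has type $(2,a,a+1;\ell^{-2})$. Suppose that $\xi_r$ has type $(2,u,v;1/4)$ with $0\le u\le v\le\ell^{3/2}$. By the pigeonhole principle, $(r,a)$ is then admissible for some $a\in[u,v]$.

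\emph{A first admissible pair.} Let $b=\ell^{0.07}$ and $N=2^{\lfloor b^{0.98}\rfloor}$. Let $Y$ be the quantile function of $\xi_{r_1}$, with $\infty$ counted as $+\infty$. Sample $\xi_{r_1}$ as $Y((i+t)/N)$, where $t\in(0,1)$ and $i\in\{0,\dots,N-1\}$ are uniform. For fixed $t$, group the indices into $N/2$ consecutive pairs.

A finite pair has gap greater than $2^{-b}$, because the closed interval it spans has mass at least $1/N>q_{r_1}(2^{-b})$. The sampled pair lies in $[-2^D,2^D]$ with probability at least $1-2\eps$. The gaps of the pairs in that interval sum to at most $2^{D+1}$, so at most $N/8$ of them exceed $2^{D+4}/N$. Thus $\xi_{r_1}$ has type $(2,\log N-D-4,b;1/2)$. Hence $(r_1,a)$ is admissible for some $a\in[\ell^{0.06},\ell^{0.07}]$.

\emph{Moving to a finer scale.} Let $(r,a)$ be admissible, with $r_1\le r\le r_2/2$ and $\ell^{0.06}\le a\le2\ell$. Let $\ell^{0.04}\le b\le2\ell$. Applying Lemma \ref{cloud}(a) $O(\log\ell)$ times raises $w$ to $1-2\eps$. Next apply Lemma \ref{cloud}(b) until $b^{0.99}/16\le\log N\le b^{0.99}/8$. This takes at most $\log\ell+1$ steps, after which $1-w\le C\ell\eps$. We arrive at a type $(N,u,v;1/2)$ with
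\[
u\ge a-CD\log\ell,\qquad v\le a+Cb\log\ell .
\]
Group each proper cloud into consecutive pairs. At least half of the gaps are at most $4\cdot2^{-u}/N$, which gives the type $(2,u+\log N-2,v;1/4)$. So there is an admissible $(r',a')$ with
\[
r'\le r+C\log\ell,\qquad a+b^{0.99}/20\le a'\le a+Cb\log\ell .
\]

\emph{Reaching $j$.} As long as $j-a\ge\ell^{0.045}$, make this move with $b=(j-a)/\log^2\ell$. We never pass $j$, and each move multiplies $j-a$ by at most $1-\ell^{-0.011}$. The process therefore stops at a rank below $r_1+\ell^{0.012}<r_2/2$, with $0\le j-a<\ell^{0.045}$. Now apply Lemma \ref{cloud}(a) until the rank is $r_2$. This raises $w$ to $1-2\eps$ and changes $u$ and $v$ by at most $r_2D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Let $r_3=r_2+\lceil\log2\ell\rceil$ and $r_4=r_3+\lceil\ell^{0.06}\rceil$. Consider the tree with root of rank $r_4$ and leaves of rank $r_2$. It has $M\le2^{C\ell^{0.06}}$ nodes. A \emph{block} is a subtree with root of rank $r_3$. There are at least $2^{\ell^{0.06}}$ blocks, and each has at least $2\ell$ leaves.

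In every block, assign the integers $j\in[\ell^{0.2},2\ell]$ to distinct leaves, and sample leaf $j$ as in Proposition \ref{pairs}. All other clouds, including those that are not proper, are single points. Call a block \emph{regular} if all its numbered leaves have proper clouds and all its nodes have modulus at most $2^{D/3}$. A block is regular with probability at least $1-\ell^C\eps$. By Proposition \ref{rough}, with probability $1-o(1)$ all $M$ nodes have modulus at most $R=2^{\ell^{0.07}}$.

Hence, with probability at least $1-\beta$, the clouds admit a \emph{reference} choice of points for which all nodes are bounded by $R$ and at least half of the blocks are regular. Fix such clouds and a reference choice. What remains random is an independent fair choice from each two-point cloud.

Let $\Phi$ be the root, as a function of the leaves, on the product of the convex hulls of the clouds. The sides of this box are at most $2^{W-\ell^{0.2}}$, and the height of the tree is at most $2\ell^{0.06}$. By (C) and induction on the rank, no node moves by more than $2^{-\ell^{0.2}/2}$ over the box. Each $\partial_i\Phi$ is a product of factors $T_r'$ along a path, and $|T_r''/T_r'|\le2/|\Theta_r|$. So each $\partial_i\Phi$ stays within a factor $2$ of its reference value, and with $L=\ell^{0.14}$,
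\[
|\Phi|\le2R,\qquad 2^{-L}\le\partial_i\Phi\le2^L,\qquad|\partial_i\partial_{i'}\Phi|\le2^L .
\]

For a two-point leaf $i$, let $a_i$ be its gap times the reference value of $\partial_i\Phi$. In a regular block, this derivative is the product of two factors. The outer one, $\Gamma\in[2^{-L},2^L]$, is common to the block. The inner one lies in $[2^{-W},2^W]$. The leaf numbered $j$ thus has $|\log(1/a_i)-j+\log\Gamma|\le2W$. Consequently,
\begin{equation}\label{dense}
\text{if $\ell^{0.3}\le t\le\ell$, each regular block has a leaf with }2^{-t-5W}\le a_i\le2^{-t}.
\end{equation}

Let $c(t)$ be the supremum of the probabilities that $\Phi$ lies in an interval of length $2^{-t}$. Take $\ell^{0.3}\le t\le t'\le\min(3t/2,\ell)$. Put $J=\{i:a_i\le2^{-t}\}$ and condition on the choices outside $J$. The gaps in $J$ are at most $2^{L-t}$, so Taylor's formula gives
\[
\Big|\Phi-\Phi_0-\sum_{i\in J}a_i'\iota_i\Big|\le M^22^{3L-2t}\le2^{-t'}.
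\]
Here $\Phi_0$ is a constant, $a_i/2\le a_i'\le2a_i$, and the $\iota_i\in\{0,1\}$ are independent and fair.

Esseen's inequality \cite{Es} states that a random variable with characteristic function $f$ lies in an interval of length $h$ with probability at most $Ch\int_0^{1/h}|f|$. For $2^t\le\tau\le2^{t'}$, we apply \eqref{dense} at $\log\tau$ and get
\[
\prod_{i\in J}|\cos(\tau a_i'/2)|\le\exp\big(-2^{\ell^{0.06}-10W}/C\big)\le2^{-\ell}.
\]
So the conditional probability that $\Phi$ lies in a given interval $I$ of length $2^{-t'}$ is at most $C2^{t-t'}$. This probability vanishes unless $\Phi$ is within $CM2^{-t}$ of $I$ for every choice in $J$. The latter event has probability at most $CMc(t)$. Therefore
\[
c(t')\le CM2^{t-t'}c(t).
\]
After $O(\log\ell)$ iterations starting from $t=\ell^{0.3}$, we find $c(\ell)\le2^{-\ell+2\ell^{0.3}}$.

Now average over the clouds and use $|\Phi|\le2R$. We see that the law of $\xi_{r_4}$ dominates a measure $\nu$ of mass at least $1-\beta$ with $q(\nu,2^{-\ell})\le2^{-\ell+3\ell^{0.3}}$. Lemma \ref{repair} with $m=\lceil\log\ell\rceil$, together with (A), gives $q_{r_4+2m}(2^{-\ell})\le2^{-\ell+4\ell^{0.3}}$. Since $r_4+2m\le\ell^{0.1}$, the theorem follows from \eqref{step}.
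\end{proof}

\section{Proof of the localization theorem}

We return to the notation of Section 2. As $X$ is countable, it suffices to prove that $\mu_{\rm cont}=0$ almost surely for a fixed $x$. For parts (3) and (2), we show that Lebesgue almost every energy is tame. For part (1), we average over a whole cluster by means of Theorem \ref{key}.

We use the Simon--Wolff criterion \cite{SW} in the form stated in \cite{K1}. If $\PP$ is conditionally a.c.\ and $\int(\la-e)^{-2}d\mu(\la)<\infty$ for almost every $(\omega,e)$, then $\mu_{\rm cont}=0$ almost surely. By Proposition \ref{det}, this hypothesis holds if almost every $(\omega,e)$ is tame.

\begin{proof}[Proof of Theorem \ref{main}(3)]
The function $f(t)=t(1+\ln(1/t))$ is subadditive on $[0,1]$, so $\sum f(\hat p_r)\le C\sum f(p_r)<\infty$. For a bounded interval $J$, the bounds \eqref{weak} give
\[
\int_J\big(\min(1,\hat p_r|k_r|)+\min(1,\hat p_r^2k_r'/N_r)\big)\,de\le C_Jf(\hat p_r).
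\]
Thus, for every $\omega$, condition \eqref{easy} holds for almost every $e$.
\end{proof}

For part (2) we need a standard Calder\'on--Zygmund estimate (cf.\ \cite{St}). Let $\cM$ be the uncentered Hardy--Littlewood maximal operator.

\begin{lem}\label{CZ}
There is $\Lambda>0$ with the following property. Let $h$ be the Borel transform of a finitely supported positive measure $\rho$ of mass at most $2$, and let $J$ be a bounded interval. Then $\int_{J\cap\{\cM\rho\le\Lambda\}}\exp(4|h|)\,de\le C_J$, where $C_J$ does not depend on $\rho$.
\end{lem}

\begin{proof}
The open set $O=\{\cM\rho>\Lambda\}$ carries $\rho$ and has measure at most $4/\Lambda$. Its Whitney intervals $I_j$ satisfy $\rho(I_j)\le C\Lambda|I_j|$. Spreading $\rho$ uniformly over each $I_j$ gives a function $0\le g\le C\Lambda\mathbf 1_O$. Outside $O$, the function $h$ differs from the Hilbert transform of $g$ by at most $C\Lambda\Psi$, where
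\[
\Psi(e)=\sum_j\frac{|I_j|^2}{(|I_j|+\operatorname{dist}(e,I_j))^2}.
\]
For $f\ge0$ we have $\int f\Psi\le C\int_O\cM f$. By duality, $\|\Psi\|_q\le Cq|O|^{1/q}$ for $q\ge2$. The Hilbert transform has norm at most $Cq$ on $L^q$. Hence $\int_{O^c}|h|^q\le(Cq\Lambda)^q|O|$ for $q\ge2$. Choose $\Lambda$ small and sum the exponential series.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
By \eqref{weak}, $\int\min(1,\hat p_r^2k_r^2)\,de\le4\hat p_r$. So the first series in \eqref{tame} converges almost everywhere.

For the second series, fix $r_0$ and a bounded interval $J$. Let $h_r=\sum_{r_0<s<r}\bar p_sk_s$. It is the Borel transform of a measure $\rho_r$, and $\rho_r\uparrow\rho_\infty$. The weight
\[
\Omega_r=\mathbf 1_{J\cap\{\cM\rho_r\le\Lambda\}}\exp(2|h_r|)
\]
depends only on $\omega$ in $Q_{r-1}$, and $\|\Omega_r\|_2\le C$ by Lemma \ref{CZ}. For all $a,t>0$,
\[
\int\min\Big(1,\frac{t^2\Omega_r(e)}{(\la-e)^2}\Big)de\le2a+\frac{Ct^2\cM\Omega_r(\la)}a .
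\]
Optimize in $a$ and sum over the terms of \eqref{poles}. By Cauchy--Schwarz,
\begin{equation}\label{wt}
\int\min\Big(1,\frac{\hat p_r^2k_r'\Omega_r}{N_r}\Big)de\le C\hat p_r\Big(\frac1{N_r}\sum_i\cM\Omega_r(\la_i)\Big)^{1/2}.
\end{equation}
Given $\omega$ in $Q_{r-1}$, the Wegner estimate (see \cite{AW}) shows that the expected counting measure of the $\la_i$ has density at most $CN_r$. Also $\|\cM\Omega_r\|_2\le C$, and $\cM\Omega_r\le C$ at distance more than $1$ from $J$. So the expectation of \eqref{wt} is at most $C\hat p_r$, which is summable.

Hence the second series in \eqref{tame} converges for almost every $(\omega,e)$ with $e\in J$ and $\cM\rho_\infty(e)\le\Lambda$. The excluded set of $e$ has measure at most $2\Lambda^{-1}\sum_{s>r_0}\bar p_s$. Let $r_0\to\infty$.
\end{proof}

We turn to part (1). A constant potential gives a translate of $\Delta$, so we may assume the setting of Section 3. Let $U$ be an open interval on which Theorem \ref{key} holds. Let $I\subset I'\subset U$ be compact intervals, with $I$ in the interior of $I'$. Since $\cE$ is countable and countably many such $I$ cover $\R\setminus\cE$, it is enough to show that $\mu_{\rm cont}(I)=0$ almost surely. Put $\bar q_r=\sup_{e\in U}q_r$. Constants may now depend on these intervals.

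\begin{lem}\label{avg}
Let $Q$ have rank $r$, and let $f$ be $F_Q$ or $-1/F_Q$. Let $z\in\Cp$ with $\re z\in I'$, and let $y>0$. Then
\begin{align}
\EE\,\im\frac{-1}{f(z)+\zeta}&\le C\,\frac{\bar q_r(y)+\im z}y&&\text{if }\im\zeta=y,\label{av1}\\
\PP(|f(z)+\zeta|\le y)&\le C(\bar q_r(y)+\im z)&&\text{if }\im\zeta\ge0.\label{av2}
\end{align}
\end{lem}

\begin{proof}
The function $z\mapsto\im(-1/(f(z)+\zeta))$ is harmonic with values in $[0,1/y]$, so it is the Poisson integral of its boundary values. At $e\in U$ the boundary value has expectation at most $C\bar q_r(y)/y$. To see this, sum over intervals of length $y$, and note that $t\mapsto-1/t$ preserves $\chi$. The complement of $U$ has Poisson measure at most $C\im z$. This proves \eqref{av1}.

The event in \eqref{av2} is empty if $\im\zeta>y$. Otherwise it implies $\im(-1/(f(z)+\zeta+iy))\ge1/(4y)$, and \eqref{av1} applies.
\end{proof}

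Put $u_r(z)=\langle\delta_x,(H_{Q_r}-z)^{-1}\varphi_r\rangle$. Let $m_r$ be the representing measure of the Herglotz function $g_r=-1/(F_r+1/S_r)$, and let $\sigma_r$ be the spectral measure of $H$ and $\varphi_r$. By \eqref{schur},
\[
G(z)=\langle\delta_x,(H_{Q_r}-z)^{-1}\delta_x\rangle+u_r^2g_r,\qquad
\int\frac{d\sigma_r(\la)}{\la-z}=F_r+F_r^2g_r=\frac1{1/F_r+S_r}.
\]
Let $\cN$ be the countable set of all eigenvalues of all the $H_Q$. Stieltjes inversion shows that, outside $\cN$,
\begin{equation}\label{meas}
d\mu=u_r^2\,dm_r,\qquad d\sigma_r=F_r^2\,dm_r .
\end{equation}
Moreover $u_r^2\le\|(H_{Q_r}-e)^{-1}\varphi_r\|^2=F_r'$ there. By \eqref{self},
\begin{equation}\label{sib}
\frac1{S_r}=\frac{n_{r+1}}{b_{r+1}}+\sum F_{Q'},
\end{equation}
where $Q'$ runs over the siblings of $Q_r$. The terms on the right are independent and have nonnegative imaginary parts.

\begin{lem}\label{visible}
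Almost surely, $\mu$-a.e.\ $e\in I\setminus\cN$ satisfies $|u_r(e)|\le2^{r^4}$ for all large $r$.
\end{lem}

\begin{proof}
Let $r$ be large, $y=2^{-r^3}$ and $R=y^{-3}$. Theorem \ref{key} gives $\bar q_r(y),\bar q_{r+1}(y)\le\sqrt y$. We first claim that
\begin{equation}\label{small}
\PP(|S_r(z)|<y^2)\le C\sqrt y\qquad\text{if }\re z\in I'\text{ and }0<\im z\le1/R .
\end{equation}
On this event, \eqref{sib} shows that either $|1/F_{Q'}(z)|\le y$ for some sibling $Q'$, or $|p_{r+1}+S_{r+1}(z)|\le2\bar ny^2$. In the second case, $|1/S_{r+1}(z)+1/p_{r+1}|\le y$. Both cases have probability at most $C\sqrt y$ by \eqref{av2}. For the second we use \eqref{sib} at rank $r+1$, conditioning on all but one sibling of $Q_{r+1}$.

Let $z_j$ be the solutions of $F_r(z)=iR$, counted with multiplicity. There are at most $N_r$ of them, they satisfy $0<\im z_j\le1/R$, and they are independent of $S_r$. Taking the logarithmic derivative of the rational function $F_r-iR$ gives
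\[
\frac{RF_r'(e)}{R^2+F_r(e)^2}=\sum_j\frac{\im z_j}{|e-z_j|^2}.
\]
By \eqref{meas}, $d\mu\le(F_r'/F_r^2)\,d\sigma_r$ outside $\cN$. Therefore
\[
\mu\{e\in I\setminus\cN:|F_r(e)|>R\}\le\frac2R\sum_j\int_I\frac{\im z_j}{|e-z_j|^2}\,d\sigma_r(e).
\]
If $\re z_j\notin I'$, the integral is at most $C$. In all cases it is at most
\[
\Big|\frac1{iR}+S_r(z_j)\Big|^{-1}\le\min\big(R,|S_r(z_j)|^{-1}\big),
\]
because $\im S_r<0$. By \eqref{small}, the expectation of the left side above is at most $CN_r(y^{-2}/R+\sqrt y)$, which is summable in $r$.

Apply the Borel--Cantelli lemma to the measure $d\PP(\omega)\,d\mu(e)$. For almost every $(\omega,e)$ with $e\in I\setminus\cN$, we get $|F_r(e)|\le2^{3r^3}$ for all large $r$. The lemma follows, since \eqref{vec} gives
\[
u_r(e)=N_r^{-1/2}(\omega(x)-e)^{-1}\prod_{s=1}^r(1-p_sF_s(e)).\qedhere
\]
\end{proof}

The next lemma takes the place of spectral averaging.

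\begin{lem}\label{wegner}
Let $A>0$, let $\ell$ be large, and let $s=\lceil\ell^{0.1}\rceil$. Let $Q'$ be a sibling of $Q_s$, and let $J$ be an interval of length $2^{1-\ell}$ centered in $I'$. On the event $|\omega(x)|\le A$,
\[
\EE\big(m_s(J)\,\big|\,\omega\text{ outside }Q'\big)\le2^{-\ell+2\sqrt\ell}.
\]
\end{lem}

\begin{proof}
Let $\eta=2^{-\ell}$, and let $z$ be the center of $J$ plus $i\eta$. Then $m_s(J)\le2\eta\im g_s(z)$. By \eqref{sib}, $g_s(z)=-1/(F_{Q'}(z)+\zeta)$, where $\zeta$ is determined by $\omega$ outside $Q'$. Its imaginary part $y$ satisfies
\[
y\ge\im F_s(z)=\eta\|(H_{Q_s}-z)^{-1}\varphi_s\|^2\ge\frac{\eta\,|\langle\delta_x,\varphi_s\rangle|^2}{\|(H_{Q_s}-\bar z)\delta_x\|^2}\ge\frac\eta{C_AN_s}.
\]
Theorem \ref{key} and (A) give $\bar q_s(y)\le C2^{\sqrt\ell}\max(y,\eta)$. By \eqref{av1}, the conditional expectation of $\im g_s(z)$ is at most $C_AN_s2^{\sqrt\ell}$. Finally, $N_s\le2^{C\ell^{0.1}}$.
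\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Choose $\kappa>0$ such that $\hat p_r\le N_r^{-2\kappa}$ for large $r$. Let $B_r$ consist of the poles of $k_r$ and the points where $|k_r|>N_r^\kappa$ or $k_r'>N_r^{1+2\kappa}$. By \eqref{weak}, $|B_r|\le6N_r^{-\kappa}$. Between poles, $k_r$ is monotone and $k_r'$ is convex, and both vanish at infinity. So each component of $B_r$ contains a pole, and there are at most $N_r$ components.

Define $\ell$ by $2^{-\ell}=N_r^{-1-\kappa}$, and let $s=\lceil\ell^{0.1}\rceil$. Then $\ell\asymp r$, and $s<r-1$ for large $r$. The set $B_r\cap I$ meets at most $CN_r$ intervals of a fixed grid of mesh $2^{1-\ell}$. Which intervals it meets depends only on $\omega$ in $Q_r\setminus Q_{r-1}$, and this set is disjoint from the siblings of $Q_s$. By \eqref{meas} and Lemma \ref{wegner},
\begin{multline*}
\EE\Big(\mathbf 1_{|\omega(x)|\le A}\ \mu\{e\in(B_r\cap I)\setminus\cN:|u_s(e)|\le2^{s^4}\}\Big)\\
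\le CN_r\,2^{2s^4}\,2^{-\ell+2\sqrt\ell}=N_r^{-\kappa}\,2^{O(\sqrt r)}.
\end{multline*}
This is summable in $r$, and $A$ is arbitrary. Combine the Borel--Cantelli lemma with Lemma \ref{visible}. Almost surely, $\mu$-a.e.\ $e\in I\setminus\cN$ belongs to only finitely many $B_r$. Such an $e$ satisfies \eqref{easy}, so it is tame. Since $\cN$ is countable, Proposition \ref{det} gives $\mu_{\rm cont}(I)=0$.
\end{proof}

\end{document}
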